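\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem}{Theorem \ref{main}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\sF}{\mathscr F}
\newcommand{\sP}{\mathscr P}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Isoperimetric inequalities for extensions]{Isoperimetric inequalities for nilpotent extensions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}: We prove that every extension of a non-elementary hyperbolic group by a finitely generated virtually abelian group satisfies a quadratic isoperimetric inequality. More generally, if the quotient is virtually nilpotent of class $c$, then the Dehn function is at most $n^{c+1}$.

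\section{Introduction}

The Dehn function of a finitely presented group records how many relators are needed to reduce a null-homotopic word of length $n$ to the empty word. Gromov \cite{Gr} showed that it is linear exactly for hyperbolic groups, and at least quadratic for all other groups. A quadratic bound is therefore the best one can expect in the presence of a subgroup $\ZZ^2$, and it is a basic sign of non-positive curvature.

Dehn functions behave badly under extensions. The double of a hyperbolic free-by-cyclic group along its fiber is a free-by-free group with exponential Dehn function, see \cite[III.$\Gamma$.6]{BH}. Cyclic extensions of hyperbolic groups seem to be much better behaved. The mapping torus of a hyperbolic surface group is automatic \cite{Ep}, so its Dehn function is at most quadratic. For free groups, the quadratic bound was proved by Macura \cite{Ma} when the automorphism grows polynomially, and by Bridson and Groves \cite{BG} in general. Sun \cite{Sun} proved it for one-ended torsion-free hyperbolic groups, using the relative hyperbolicity theorem of Dahmani and Krishna \cite{DK}, and asked whether it holds for mapping tori of all hyperbolic groups.

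These results concern one automorphism at a time. Their proofs rest on $t$-corridors or on the relative hyperbolicity of the mapping torus, and neither tool is adequate for two commuting automorphisms. The regions between $t$-corridors no longer lie in a hyperbolic group, and an extension by $\ZZ^2$ need not be relatively hyperbolic even when every non-trivial element of $\ZZ^2$ acts with exponential growth. This suggests a wider problem.

\begin{question}
For which groups $Q$ does every extension of a hyperbolic group by $Q$ satisfy a quadratic, or at least a polynomial, isoperimetric inequality?
\end{question}

For nilpotent groups of class $c$, Gersten, Holt and Riley \cite{GHR} proved the bound $n^{c+1}$. Our main result is a common generalization of their theorem and that of Bridson and Groves.

\begin{theorem}\label{main}
Let $1\to G\to E\to Q\to 1$ be exact, where $G$ is a non-elementary hyperbolic group and $Q$ is finitely generated and virtually nilpotent of class $c\geq 1$. Then the Dehn function of $E$ satisfies $\delta_E(n)\preceq n^{c+1}$. In particular, if $Q$ is virtually abelian, then $E$ satisfies a quadratic isoperimetric inequality.
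\end{theorem}

The group $G$ may have torsion and infinitely many ends, and the extension need not split. To our knowledge the statement is new already for $F_n\rtimes\ZZ^2$. The special case $Q=\ZZ$ answers Sun's question, since mapping tori of elementary groups are virtually abelian. In general two-ended groups $G$ must be excluded, as the Heisenberg group shows.

The exponent $c+1$ is attained when $Q$ is free nilpotent of rank two and $E=G\times Q$, see \cite{BMS}. Some non-abelian nilpotent groups have quadratic Dehn function \cite{Al}, but even for these the quadratic bound does not pass to extensions.

\begin{theorem}\label{sharp}
If a finitely generated nilpotent group $Q$ is not virtually abelian, then there is a semidirect product $E=F\rtimes Q$, with $F$ non-abelian free of finite rank, such that $\delta_E(n)\succeq n^3$.
\end{theorem}

The proof of Theorem~\ref{main} has two main ingredients. The first is a combination theorem for a group that maps to $\ZZ^k$ and acts on a fine hyperbolic graph. The edge stabilizers may be infinite, provided that they map to $\ZZ^k$ with finite kernel. We show that the quadratic inequality passes from the vertex stabilizers to the whole group if it is accompanied by a convexity property of such subgroups. This property replaces the bound on corridor lengths in \cite{BG}. As in \cite{Sun}, a linear number of cells is removed first, and the remaining loop is filled in a simpler space. For other bounds on Dehn functions of groups acting on trees and complexes, see \cite{LW}.

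The second ingredient is a hierarchy of such actions for every extension of $G$ by $\ZZ^k$. It is built from the JSJ theory of Guirardel and Levitt \cite{GL15}, and from the work of Guirardel and Horbez \cite{GH22} and of Dahmani and Li \cite{DL} on automorphisms of free products. The same decompositions show that finitely generated nilpotent subgroups of $\Aut(G)$ are virtually abelian, as is known for surface groups \cite{BLM} and free groups \cite{BFH}. This reduces the nilpotent case to the abelian one. The results of \cite{BG}, \cite{Ma} and \cite{Sun} are not used.

Section~\ref{preliminary} collects the results that we quote. In Section~\ref{diagrams} we describe two operations on van Kampen diagrams and prove the combination theorem. Section~\ref{splittings} constructs the actions to which it applies. Theorems~\ref{main} and~\ref{sharp} are proved in Section~\ref{proof}.

\section{Preliminaries}\label{preliminary}

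We refer to \cite{BH} for background on hyperbolic spaces, van Kampen diagrams and graphs of groups. If a group $H$ acts on a set, $H_x$ denotes the stabilizer of $x$.

\subsection{(Relatively) Hyperbolic groups}

A \emph{circuit} in a graph is an embedded closed edge path. A graph is \emph{fine} if each edge lies in only finitely many circuits of each length.

\begin{definition}[\cite{Bo12}]
A group $H$ is \emph{hyperbolic relative to} a family $\sP$ of subgroups if it acts on a connected fine hyperbolic graph, with finitely many orbits of edges and finite edge stabilizers, so that $\sP$ is the set of infinite vertex stabilizers.
\end{definition}

The members of $\sP$ are the \emph{peripheral subgroups}. A subgroup is \emph{elementary} if it is finite, two-ended or contained in a peripheral subgroup. For a hyperbolic group we take $\sP=\emptyset$ unless stated otherwise. We use three standard facts, see \cite{Bo12}, \cite{Hr}.

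\begin{enumerate}
\item[(R1)] If $H$ is finitely generated, the graph may be taken to be a coned-off Cayley graph. Then $H$ acts freely on the edges, and the vertices with non-trivial stabilizer, called \emph{cone vertices}, correspond bijectively to the members of $\sP$.
\item[(R2)] An abelian subgroup of $H$ is finite, or fixes a vertex, or is virtually generated by a loxodromic element.
\item[(R3)] Relative hyperbolicity passes to quotients by finite normal subgroups, and to finite extensions that preserve $\sP$. The new peripheral subgroups are the images, respectively the normalizers, of the old ones.
\end{enumerate}

\subsection{Dehn functions}

We write $f\preceq g$ if $f(n)\leq Cg(Cn+C)+Cn+C$ for some $C$. Up to the resulting equivalence, the Dehn function $\delta_E$ is a quasi-isometry invariant. To prove that $E$ is finitely presented with $\delta_E\preceq n^2$, it is enough to find a connected graph with a free cocompact $E$-action in which every closed path of length $n$ bounds a diagram with $O(n^2)$ cells of uniformly bounded perimeter.

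\begin{theorem}[{\cite{Pa}, see also \cite[Lemma 2.2]{GS}}]\label{radius}
In a finite presentation with $\delta\preceq n^2$, every null-homotopic word of length $n$ is freely equal to a product $\prod_{i=1}^N u_i^{-1}r_i^{\pm1}u_i$, where the $r_i$ are relators, $N=O(n^2)$ and $|u_i|=O(n)$.
\end{theorem}

\begin{theorem}[\cite{GHR}]\label{nilpotent}
If $S$ is finitely generated and nilpotent of class $c$, then $\delta_S\preceq n^{c+1}$.
\end{theorem}

\subsection{Graphs of groups and JSJ decompositions}

A \emph{proper factor} of a hyperbolic group $G$ is a vertex stabilizer of a $G$-tree that has finite edge stabilizers and no global fixed point. Proper factors are quasiconvex, hence hyperbolic. Finite subgroups of $G$ have bounded order, so by accessibility \cite{Li} there is no infinite chain $G>G_1>G_2>\cdots$ in which each term is a proper factor of the preceding one. We may therefore argue by induction on proper factors.

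A vertex group of a splitting is \emph{QH} if, modulo a finite normal subgroup, it is the fundamental group of a compact hyperbolic $2$-orbifold, and the incident edge groups map into boundary subgroups.

\begin{theorem}[{\cite[Section 3]{GL15}}]\label{JSJ}
Let $M$ be one-ended and hyperbolic relative to a possibly empty family $\sP$ of finitely generated proper subgroups. There is a minimal $M$-tree, possibly a point, which is invariant under all automorphisms preserving $\sP$ and has the following properties.
\begin{enumerate}
\item Each edge has infinite stabilizer, and joins a vertex with maximal elementary stabilizer to a vertex with non-elementary stabilizer. Distinct vertices have distinct stabilizers.
\item Each non-elementary vertex group $R$ is QH or rigid. A rigid group $R$ is finitely generated, and hyperbolic relative to the family $\sP_R$ formed by the incident edge groups and the members of $\sP$ contained in $R$. Only finitely many outer automorphisms of $R$ preserve $\sP_R$.
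\end{enumerate}
\end{theorem}

By (1), distinct edges at a non-elementary vertex have non-commensurable stabilizers. Also, if $M$ is normal in a group $E$ that preserves $\sP$, then the action extends to $E$. When $\sP=\emptyset$, one-endedness implies that every boundary subgroup of a QH vertex is commensurable with an incident edge group, see \cite{Bo98}, \cite{GL17}.

\subsection{Mapping tori of free products}

Let $\Gamma=\Gamma_1*\dots*\Gamma_p*F_r$ be finitely generated, with each $\Gamma_i$ non-trivial. The set $\sF$ of all conjugates of the $\Gamma_i$ is a \emph{free factor system}, and it is \emph{proper} if $\sF\neq\{\Gamma\}$. Free factor systems are ordered by inclusion of their members, and chains have bounded length. A \emph{Grushko tree} is a minimal $\Gamma$-tree with trivial edge stabilizers whose non-trivial vertex stabilizers are the members of $\sF$.

Assume that $\Gamma$ is not cyclic. A proper system is \emph{sporadic} if $(p,r)$ is $(2,0)$ or $(1,1)$. In this case the Grushko tree with one orbit of edges is invariant under all automorphisms preserving $\sF$.

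Let $\Out(\Gamma,\sF)$ be the group of outer automorphisms preserving each conjugacy class in $\sF$. We call a subgroup \emph{fully irreducible} if none of its finite-index subgroups preserves a strictly larger proper free factor system. An element is fully irreducible if the cyclic group it generates is.

\begin{theorem}\label{GH}
Let $\sF$ be proper and non-sporadic, and let $\Delta\leq\Out(\Gamma,\sF)$ be finitely generated, nilpotent and fully irreducible.
\begin{enumerate}
\item $\Delta$ contains a fully irreducible element.
\item A finite-index subgroup of $\Delta$ preserves, up to scaling, a minimal action of $\Gamma$ on an $\RR$-tree $U$ with the following properties.
\begin{enumerate}
\item Arc stabilizers are trivial. Each non-trivial point stabilizer belongs to $\sF$ or is infinite cyclic.
\item Call a point \emph{special} if it is a branch point or has non-trivial stabilizer. Special points exist, and there are finitely many orbits of directions at special points.
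\item Every arc is covered by finitely many translates of any given non-degenerate arc.
\end{enumerate}
\end{enumerate}
\end{theorem}

Part (1) is the subgroup classification of Guirardel and Horbez \cite{GH22}. They also show that fully irreducible elements are loxodromic on the relative free factor graph, whose boundary points are classes of arational trees. A nilpotent group $\Delta$ therefore virtually fixes such a class. Projectively, the class is a finite-dimensional simplex \cite{GH19}, so $\Delta$ virtually fixes a vertex $U$ of it. Properties (a)--(c) hold for all arational trees by the work of Horbez \cite{Ho14}, \cite{Ho17}.

\begin{theorem}[\cite{DL}]\label{DL}
Let $\sF$ be proper and non-sporadic, and let $\varphi\in\Out(\Gamma,\sF)$ be fully irreducible. Then the mapping torus $M_\varphi=\Gamma\rtimes_\varphi\ZZ$ is hyperbolic relative to the suspensions of the maximal polynomially growing subgroups of $\Gamma$. These subgroups are the members of $\sF$ and possibly some infinite cyclic groups.
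\end{theorem}

Here growth is measured by translation length in a Grushko tree. The suspension of such a subgroup is its normalizer in $M_\varphi$, which meets $\Gamma$ in the subgroup itself. The last sentence of the theorem holds because these subgroups fix points in the attracting tree of $\varphi$, whose point stabilizers are as in Theorem~\ref{GH}(2a). See \cite{Ho17} and the discussion in \cite[Section 3]{DKM}.

\section{Operations on van Kampen diagrams}\label{diagrams}

In this section $E$ is a finitely generated group with a word metric $d$, and $\pi\colon E\to\ZZ^k\subset\RR^k$ is a homomorphism. Subgroups of $E$ are equipped with the restriction of $\pi$ and with their own word metrics.

\subsection{Flats and segments}

\begin{definition}
A subgroup $A\leq E$ is a \emph{flat} if $\pi|_A$ has finite kernel. Fix $r_A$ such that $\pi(A)$ is $r_A$-dense in its linear span. An \emph{$A$-segment} is a map $\alpha$ from $[0,1]$ to a left coset of $A$ such that
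$$\big|\pi\alpha(s)-(1-s)\pi\alpha(0)-s\pi\alpha(1)\big|\leq r_A\quad\text{for all } s.$$
\end{definition}

A flat is virtually abelian, and any two points of one of its cosets are joined by a segment. The map $\pi$ is Lipschitz, and conversely
\begin{equation}\label{flat}
d(x,y)=O\big(|\pi(x)-\pi(y)|+1\big)\quad\text{for } x,y\in gA.
\end{equation}

\begin{remark}\label{close}
By \eqref{flat}, a map $[0,1]\to E$ that stays near a coset of $A$, and whose composition with $\pi$ stays near an affine map, is uniformly close to an $A$-segment. This applies to reparametrized restrictions of segments. It also lets us replace a flat by a finite-index subgroup or by a conjugate, since $gA$ is at bounded distance from $gh^{-1}(hAh^{-1})$ for fixed $h$.
\end{remark}

\begin{definition}
The group $E$ is \emph{convex} if for all flats $A$ and $B$ there is a constant $C$ such that every $A$-segment $\alpha$ and every $B$-segment $\beta$ satisfy
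$$d(\alpha(s),\beta(s))\leq C\big(d(\alpha(0),\beta(0))+d(\alpha(1),\beta(1))+1\big)\quad\text{for all } s.$$
It is \emph{tame} if it is convex, finitely presented and $\delta_E\preceq n^2$.
\end{definition}

Note that $C$ is independent of the cosets that contain $\alpha$ and $\beta$.

\begin{lemma}\label{virtual}
If a finite-index subgroup $E'$ of $E$ is tame, then so is $E$. If $E$ is virtually abelian, then it is tame.
\end{lemma}

\begin{proof}
Write $g\in E$ as $g'h$, with $g'\in E'$ and $h$ in a finite transversal. By Remark~\ref{close}, a segment in $gA$ is uniformly close to a segment in $g'(hAh^{-1}\cap E')$. Only finitely many flats of $E'$ arise from a given $A$, which proves the first claim. In a free abelian group, $A$-segments are uniformly close to Euclidean segments, so the second claim follows from the convexity of the norm.
\end{proof}

\subsection{Admissible graphs}

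\begin{definition}
An \emph{admissible graph} for $E$ is a connected, fine, hyperbolic graph $X$ on which $E$ acts cocompactly and without inversions, so that edge stabilizers are flats and any two edges of a circuit have the same stabilizer.
\end{definition}

For example, the Bass--Serre tree of a splitting over flats is admissible. The rest of this section proves the following combination theorem.

\begin{theorem}\label{combination}
If $E$ has an admissible graph $X$ whose vertex stabilizers are tame, then $E$ is tame.
\end{theorem}

We first build a model $Z$ for $E$ that lies over $X$. Choose representatives $v$ for the orbits of vertices, and a finite generating set of each $E_v$. Choose representatives $e$ for the orbits of edges so that $e$ runs from $v$ to $t_ev'$, where $v,v'$ are representatives and $t_e\in E$. The graph $Z$ has the vertices $(g,v)$ with $g\in E$, and two kinds of edges:
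\begin{itemize}
\item an edge from $(g,v)$ to $(gx,v)$ for each generator $x$ of $E_v$;
\item an edge from $(g,v)$ to $(gt_e,v')$ for each $e$ as above, called a \emph{crossing} over the edge $ge$.
\end{itemize}
The graph $Z$ is connected, and $E$ acts on it freely and cocompactly. From now on $d$ is the metric of $Z$. We put $\pi(g,v)=\pi(g)$, and evaluate $\pi$ on a crossing at its initial vertex. The formula $p(g,v)=gv$ defines a projection $p\colon Z\to X$. The \emph{vertex space} $Z_u=p^{-1}(u)$ is a copy of the Cayley graph of some $E_v$. We record two properties.

\begin{enumerate}
\item[(Z1)] The crossings over an edge of $X$ are indexed by a coset of a flat $E_e$, so any two of them, $c$ and $c'$, are joined by a segment of crossings. In each adjacent vertex space, the endpoints of these crossings trace a segment for one of finitely many flats. In particular, the endpoints of $c$ and $c'$ are at distance $O(|\pi(c)-\pi(c')|+1)$ inside that vertex space.
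\item[(Z2)] For each $L$ there is $L'$ with the following property. If $c$ is a crossing over an edge of a circuit of length at most $L$, then this circuit is the projection of a closed path through $c$ of length at most $L'$.
\end{enumerate}
Property (Z2) holds because there are finitely many orbits of crossings, $X$ is fine, and vertex spaces are connected.

\subsection{Pushing across circuits}

Since $X$ is hyperbolic, there is $L$ such that every closed path of length $n$ in $X$ bounds a diagram with at most $Ln$ cells, each attached along a circuit of length at most $L$. Take $L'$ from (Z2). A \emph{push} is the operation that replaces a crossing $c$ of a path in $Z$ by the rest of a closed path of length at most $L'$ through $c$. It uses one cell of bounded perimeter and adds a bounded amount of length.

\begin{lemma}\label{push}
A closed path $\gamma$ in $Z$ with $n$ crossings can be changed by at most $Ln$ pushes into a path whose projection is null-homotopic in the graph $X$.
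\end{lemma}

\begin{proof}
Take a diagram for $p\gamma$ as above. If it has a $2$-cell, then some $2$-cell has an edge on the boundary path. This edge comes from a crossing of $\gamma$, which we push across the cell using (Z2). The projection of the new path bounds the diagram obtained by deleting the open edge and the open cell. We repeat this until the diagram is a tree.
\end{proof}

\subsection{Cutting along straight corridors}

\begin{proposition}\label{area}
Under the hypotheses of Theorem~\ref{combination}, $E$ is finitely presented and $\delta_E\preceq n^2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{push}, it is enough to fill a based closed path $\gamma$ of length $n$ whose projection freely reduces to a point. A free reduction matches the crossings of $\gamma$ in pairs. Matched crossings lie over the same edge, and no two pairs are linked. The \emph{weight} of a pair $c,c'$ is the length $w$ of the subpath of $\gamma$ that begins with $c$ and ends with $c'$.

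Join $c$ to $c'$ by a segment of crossings $\sigma$. Since $|\pi(c)-\pi(c')|=O(w)$, consecutive crossings in the sequence $\sigma(j/w)$, $0\leq j\leq w$, are joined by paths of bounded length in both adjacent vertex spaces. This gives a corridor of $w$ cells of bounded perimeter. All the corridors together contain at most $n^2$ cells.

The corridors cut a disc bounded by $\gamma$ into regions, and the boundary of each region is a loop in one vertex space. The regions are the vertices of a tree, which we root at the region containing the base point. The boundary of the root has length $O(n)$, so it can be filled with $O(n^2)$ cells.

For any other region $R$, let $n_R$ be the weight of the corridor between $R$ and its parent. Let $n_1\geq n_2\geq\cdots$ be the weights of the corridors leading to its children, with $n_1=0$ if there are none. Put $m_R=n_R-n_1\geq2$. We claim that
\begin{equation}\label{region}
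\mathrm{Area}(\partial R)=O(m_Rn_R).
\end{equation}

If $R$ has no children, then $\partial R$ has length $O(n_R)$ and the claim is clear. Otherwise $\partial R$ consists of a side of the corridor of weight $n_R$, a side of the corridor of weight $n_1$, and two paths joining their ends. These two paths are made of arcs of $\gamma$ and sides of the remaining corridors, so they have length $O(m_R)$. By convexity of the vertex group, the two segments followed by the long sides stay $O(m_R)$-close in the vertex space. Join the two sides by geodesics near the parameters $i/N$, where $N=\lceil n_R/m_R\rceil$. This cuts $\partial R$ into $N$ loops of length $O(m_R)$, each of area $O(m_R^2)$, and proves \eqref{region}.

Finally, $\sum_i n_i\leq n_R$ gives
$$m_Rn_R=n_R^2-n_1n_R\leq n_R^2-\sum_i n_i^2.$$
The right-hand sides telescope over the tree, so $\sum_R m_Rn_R\leq n^2$.
\end{proof}

\subsection{Convexity}

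\begin{lemma}\label{axis}
Every flat has a free abelian subgroup $A_0\times\langle a\rangle$ of finite index such that either $a=1$ and $A_0$ fixes a vertex $o$ of $X$, or $a$ is loxodromic and $A_0$ fixes pointwise a path from a vertex $o$ to $ao$.
\end{lemma}

\begin{proof}
We may assume that the flat $A$ is free abelian. It acts on the tree whose vertices are the cut vertices and the biconnected components of $X$. Suppose first that it has no fixed point there. Then it acts by translations on a line, so $A=A_0\times\langle a\rangle$, where $A_0$ fixes the cut vertices on this line. The element $a$ is loxodromic on $X$, because a path between two of these cut vertices visits all the intermediate ones.

Otherwise $A$ fixes a cut vertex or preserves a biconnected component $Y$. Any two edges of $Y$ lie on a common circuit, so all edges of $Y$ have the same stabilizer $C$. Hence $E_Y/C$ acts on the convex subgraph $Y$ cocompactly and freely on edges, and (R2) applies to the image of $A$. So a finite-index subgroup of $A$ either fixes a vertex, or has the form $A_0\times\langle a\rangle$ with $A_0\leq C$ and $a$ loxodromic.

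In both loxodromic cases $A_0$ fixes vertices $o$ and $ao$. In a fine graph there are finitely many geodesics between two vertices, so a finite-index subgroup of $A_0$ fixes one of them.
\end{proof}

\begin{proposition}\label{convex}
Under the hypotheses of Theorem~\ref{combination}, $E$ is convex.
\end{proposition}

\begin{proof}
By Remark~\ref{close}, it is enough to consider flats $A=A_0\times\langle a\rangle$ and $B=B_0\times\langle b\rangle$ as in Lemma~\ref{axis}, with vertices $o_A$ and $o_B$. Fix a vertex $z_A\in Z$ over $o_A$ and identify each coset $gA$ with $gAz_A$. Do the same for $B$. Let $\alpha$ and $\beta$ be segments in $gA$ and $hB$, and let $m\geq1$ bound both $d(\alpha(0),\beta(0))$ and $d(\alpha(1),\beta(1))$. We must show that $d(\alpha(s),\beta(s))=O(m)$. All constants are independent of $g,h,\alpha,\beta$ and $m$.

\emph{Step 1: $\alpha$ is an $A_0$-segment and $\beta$ is a $B_0$-segment.} Each segment then lies in one vertex space. For $i=0,1$, let $\gamma_i$ be a geodesic from $\alpha(i)$ to $\beta(i)$. Close up $\gamma_0$ and $\gamma_1$ by paths in the two vertex spaces and apply Lemma~\ref{push}. Pushes affect only crossings. So we obtain new paths $\gamma_0,\gamma_1$ of length $O(m)$, with the same endpoints, whose projections freely reduce to the same path $e_1\cdots e_r$. In particular $r=O(m)$.

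Fix free reductions, and let $c_j^i$ be the crossing of $\gamma_i$ that survives as $e_j$. The surviving crossings cut $\gamma_i$ into $r+1$ pieces, of lengths $l_0^i,\dots,l_r^i$. Each piece stays in one vertex space, apart from disjoint excursions that leave and return over the same edge. By (Z1), an excursion of length $l$ can be replaced by a path of length $O(l)$ in that vertex space. So the endpoints of the $j$-th piece are at distance $O(l_j^i)$ inside their vertex space.

Join $c_j^0$ to $c_j^1$ by a segment of crossings $\sigma_j$. Apply the convexity of the vertex groups to consecutive terms of the sequence $\alpha,\sigma_1,\dots,\sigma_r,\beta$. Only finitely many pairs of flats occur, so
$$d(\alpha(s),\beta(s))\leq r+\sum_{j=0}^r O(l_j^0+l_j^1+1)=O(m).$$

\emph{Step 2: $d_X(p\alpha(0),p\alpha(1))=O(m)$.} The same bound then holds for $\beta$. If $a$ is loxodromic, its exponent in $\alpha(0)^{-1}\alpha(1)$ is $O(m)$. So by \eqref{flat}, $\alpha$ is $O(m)$-close to an $A_0$-segment. Similarly $\beta$ is $O(m)$-close to a $B_0$-segment, and Step 1 applies.

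\emph{Step 3: the general case.} Put $\ell=d_X(p\alpha(0),p\alpha(1))$ and $\ell'=d_X(p\beta(0),p\beta(1))$, so that $|\ell-\ell'|\leq 2m$. Let $D\geq1$ be a large constant, to be chosen below. By Step 2 we may assume that $\ell>2Dm$. Then both $a$ and $b$ are loxodromic.

The distance $d_X(o_A,a^jo_A)$ differs by a bounded amount from a multiple of $|j|$. The exponent of $a$ along $\alpha$ is affine in $s$ up to a bounded error, since it is a linear function of $\pi$ on $A$. The same holds for $\beta$. Hence
\begin{equation}\label{speed}
\begin{split}
d_X(p\alpha(s),p\alpha(s'))&=|s-s'|\,\ell+O(1),\\
d_X(p\beta(s),p\beta(s'))&=|s-s'|\,\ell'+O(1).
\end{split}
\end{equation}

Let $X_A$ be the union of the $A$-translates of the path given by Lemma~\ref{axis}. The group $A_0$ acts trivially on it, so $X_A$ is locally finite, quasi-isometric to a line, and quasi-isometrically embedded in $X$. Let $P$ be a shortest path in $gX_A$ from $p\alpha(0)$ to $p\alpha(1)$, and define $P'\subset hX_B$ in the same way. These paths are embedded uniform quasi-geodesics of $X$. So there is a constant $K$, independent of $D$, such that every vertex of $P$ at distance at least $m+K$ from the ends of $P$ is $K$-close to $P'$.

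Put $s_0=Dm/\ell$ and let $s\in[s_0,1-s_0]$. Choose an edge $e$ of $P$ at bounded distance from $p\alpha(s)$ in $gX_A$. Consider the subpath of $P$ that extends $r$ edges to each side of $e$. Join its two ends to $P'$ by paths of length at most $K$, and close up along $P'$. We choose the constant $r$ so large that the two joining paths are disjoint, and that each of them misses $e$ and the opposite half of the subpath. We then choose $D$ so large that, by \eqref{speed}, the subpath exists and its ends are at distance at least $m+K$ from the ends of $P$.

The resulting closed path has bounded length. Either $e$ lies on $P'$, or $e$ occurs exactly once in the closed path. In the second case $e$ lies on a circuit contained in the closed path, and this circuit must use an edge of $P'$. In both cases there is an edge $f$ of $P'$ that equals $e$ or lies with $e$ on a circuit of bounded length.

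Since $X_A$ is locally finite, $\alpha(s)$ is at bounded distance from a crossing over $e$. By (Z2), it is at bounded distance from a crossing $c$ over $f$. On the other hand, $f$ is at bounded distance from some $p\beta(s')$. Comparing distances from the initial points in \eqref{speed} gives $|s'\ell'-s\ell|=O(m)$, and hence $|s'-s|\ell'=O(m)$. So, after multiplying $\beta(s)$ by a power $b^j$ with $|j|=O(m)$, we reach a point at bounded distance from a crossing $c'$ over $f$.

The maps $\pi\alpha$ and $\pi\beta$ are affine up to a bounded error and are $O(m)$-close at the endpoints, so $|\pi\alpha(s)-\pi\beta(s)|=O(m)$. Therefore $|\pi(c)-\pi(c')|=O(m)$, and (Z1) gives $d(\alpha(s),\beta(s))=O(m)$.

This treats $s\in[s_0,1-s_0]$. The restrictions of $\alpha$ and $\beta$ to $[0,s_0]$ and to $[1-s_0,1]$ now have $O(m)$-close endpoints, and Step 2 applies to them.
\end{proof}

Propositions~\ref{area} and~\ref{convex} prove Theorem~\ref{combination}.

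\section{Operations on graphs of groups}\label{splittings}

In this section $G$ is a non-elementary hyperbolic normal subgroup of $E$, and $\pi\colon E\to Q=E/G$ is the projection, with $Q$ finitely generated and nilpotent. The \emph{fiber} of a subgroup $H\leq E$ is $H\cap G$. To \emph{shrink} $E$ is to replace it by a finite-index subgroup containing $G$. We often use the following observation: if $E$ acts on a set with finitely many $G$-orbits, then every stabilizer has finite-index image in $Q$.

A \emph{block tree} is an $E$-tree with finitely many $G$-orbits of edges, whose vertices are divided invariantly into \emph{blocks} and \emph{joints}, so that each edge connects a block to a joint. It may consist of a single block.

\subsection{Refining the JSJ decomposition}

\begin{lemma}\label{oneend}
If $G$ is one-ended, then there is a block tree whose joints have two-ended fibers, and in which the stabilizer of each block $w$ has a normal subgroup $C_w$ such that:
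\begin{enumerate}
\item $C_w\cap G$ is finite, and $C_w$ fixes every edge at $w$;
\item $E_w/C_wG_w$ is finite or two-ended;
\item $E_w/C_w$ is finitely generated and relatively hyperbolic, and its peripheral subgroups are in equivariant bijection with the edges at $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $E$ acts on the tree that Theorem~\ref{JSJ} provides for $G$. Its elementary vertices will be joints and its rigid vertices will be blocks. For a rigid vertex $w$, let $C_w$ be the centralizer of $G_w$ in $E_w$. It meets $G$ in the finite center of $G_w$, and it fixes the edges at $w$ because they have distinct $G$-stabilizers. The image of $E_w$ in $\Out(G_w)$ is finite. This gives (2), and (3) follows from (R3).

Now let $v$ be a QH vertex. The quotient of $G_v$ by its maximal finite normal subgroup has a characteristic finite-index subgroup $\pi_1\Sigma$, where $\Sigma$ is a compact orientable surface. The edges at $v$ correspond to the boundary lines of the universal cover of $\Sigma$. So $E_v$ acts on $\pi_1\Sigma$ preserving the boundary subgroups, and it maps to the extended mapping class group of $\Sigma$ with virtually nilpotent image. By \cite{BLM} and \cite{Iv}, this image preserves a possibly empty multicurve such that the group induced on each complementary piece is finite or is virtually generated by a pseudo-Anosov class.

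Replace $v$ by the subdivided tree dual to the lifts of this multicurve. The lifts of the curves become joints and the lifts of the pieces become blocks. Each old edge is attached to the block containing the corresponding boundary line.

For a new block $w$, let $\Lambda$ be its stabilizer in $\pi_1\Sigma$, and let $C_w$ be the kernel of $E_w\to\Aut(\Lambda)$. The group $\Lambda$ has trivial center and the edges at $w$ correspond to its boundary subgroups, so (1) holds. The group $E_w/C_w$ contains with finite index either $\Lambda$ or the mapping torus of a pseudo-Anosov automorphism of $\Lambda$. The former is hyperbolic relative to its boundary subgroups. The latter is hyperbolic relative to its cusp subgroups by Thurston's theorem \cite{Th}. This gives (2) and (3).
\end{proof}

\subsection{Splittings over finite groups}

The next lemma reduces groups with torsion to free products. Its starting point is the tree of cylinders for finite edge groups, as used in \cite{GL15}.

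\begin{lemma}\label{manyends}
If $G$ has infinitely many ends, then after shrinking $E$ one of the following holds.
\begin{enumerate}
\item[(a)] $E$ acts without inversions on a tree on which $G$ acts cocompactly, with finite edge stabilizers and no global fixed point.
\item[(b)] There is a block tree with one orbit of blocks, in which the fibers of the joints are proper factors of $G$. For a block $w$, there are a finite subgroup $F\leq G_w$, normal in $E_w$, and a proper non-sporadic free factor system $\sF$ of the finitely generated group $\Gamma=G_w/F$, such that $E_w$ maps onto a fully irreducible subgroup of $\Out(\Gamma,\sF)$. The edges at $w$ are in equivariant bijection with the members of $\sF$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be the least order of a finite group over which $G$ splits. By accessibility, there is a non-trivial minimal $G$-tree $T_0$ whose edge stabilizers have order $q$ and whose vertex stabilizers do not split over groups of order at most $q$. Let $\mathcal E$ be the set of its edge stabilizers, and $\mathcal V$ the set of its vertex stabilizers of order greater than $q$.

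Any two such trees have the same elliptic subgroups, so each maps equivariantly onto the other. The set $\mathcal V$ consists of the maximal elliptic subgroups of order greater than $q$. Each edge stabilizer of one tree contains an edge stabilizer of the other, and hence equals it. So $\mathcal E$ and $\mathcal V$ are invariant under $\Aut(G)$.

Let $T$ be the bipartite graph in which $F\in\mathcal E$ is joined to $V\in\mathcal V$ when $F<V$. The subtrees $\Fix(F)$ partition the edges of $T_0$, and two of them can only meet in a vertex whose stabilizer lies in $\mathcal V$. Hence $T$ is a tree. The group $E$ acts on it by conjugation, with finitely many $G$-orbits of edges. The $G$-stabilizer of the edge $(F,V)$ is the normalizer $N_V(F)$.

Suppose that $N_V(F)=F$ for some edge. Take an edge $\epsilon$ of $\Fix(F)$ at the vertex fixed by $V$, and take $g\in V\setminus F$. Then $g\epsilon$ does not lie in $\Fix(F)$. Since $T_0$ is minimal and irreducible, the segment $\epsilon\cup g\epsilon$ lies in the axis of some element of $G$. In $T$ this element has an axis through the edge $(F,V)$. Collapsing all edges outside the $E$-orbit of $(F,V)$ gives (a).

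Suppose now that $N_V(F)\neq F$ for all edges, and fix $F\in\mathcal E$. The normalizer $N_G(F)$ is quasiconvex, hence finitely generated. The group $\Gamma=N_G(F)/F$ acts cocompactly on $\Fix(F)$ with trivial edge stabilizers. This tree has no leaves. Indeed, a vertex with $G$-stabilizer $F$ has all its edges in $\Fix(F)$, and any other vertex has non-trivial stabilizer in $\Gamma$. Hence the groups $N_V(F)/F$ form a proper free factor system $\sF_0$ of $\Gamma$, invariant under $N_E(F)$. The group $\Gamma$ is not cyclic, for otherwise $\sF_0$ would be empty and $G=N_G(F)$ would be two-ended.

Choose $\sF\geq\sF_0$ maximal among the proper free factor systems that have finite orbit under $N_E(F)$. Shrink $E$ so that $N_E(F)$ maps to $\Out(\Gamma,\sF)$. Its image is fully irreducible.

Given a tree $Y$ with a marked vertex for each member of $\sF$, we perform the following operation on $T$. Replace every vertex in the $E$-orbit of $F$ by a copy of $Y$. Attach the edge $(F,V)$ to the vertex marked by the member of $\sF$ that contains $N_V(F)/F$, and likewise at the other copies. Then collapse all the old edges.

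If $\sF$ is sporadic, let $Y$ be the subdivision of the invariant Grushko tree. The result is a tree as in (a). Otherwise let $Y$ be the star whose leaves are the members of $\sF$. The result is a block tree, whose blocks are the centers of the stars. Using Grushko trees in place of the stars gives a $G$-tree with finite edge stabilizers and no global fixed point, in which the fibers of the joints appear as vertex stabilizers. So these fibers are proper factors, and (b) holds.
\end{proof}

\subsection{Construction of admissible graphs}

When $Q=\ZZ^k$, the flats of $E$ are the subgroups with finite fiber. We use the following \emph{gluing operation}. Suppose that a group acts cocompactly on a bipartite tree of blocks and joints. Suppose also that the stabilizer of each block $w$ has an admissible graph $Y_w$, and that the edges at $w$ inject equivariantly into the vertices of $Y_w$. Replace each $w$ by $Y_w$, equivariantly, and collapse the edges of the tree.

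The resulting graph is a tree-like union of the graphs $Y_w$ along single vertices, and each circuit lies in one of them. Hence it is admissible. Its vertex stabilizers are those of the joints and those of the unattached vertices of the $Y_w$.

\begin{proposition}\label{hierarchy}
Suppose that $Q=\ZZ^k$. After shrinking, $E$ has an admissible graph in which the fiber of each vertex stabilizer is finite, two-ended or a proper factor of $G$.
\end{proposition}

\begin{proof}
If $G$ is one-ended, take the tree of Lemma~\ref{oneend}, and let $Y_w$ be a coned-off Cayley graph of $E_w/C_w$. All its edges have stabilizer $C_w$, so it is admissible for $E_w$. The gluing operation gives the result. In case (a) of Lemma~\ref{manyends}, the tree itself is the required graph.

Consider case (b), and put $\bar E=E_w/F$. By the gluing operation, it is enough to find an admissible graph for $\bar E$ in which $\sF$ injects equivariantly into the vertex set and all remaining vertices have finite or two-ended fibers.

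By Theorem~\ref{GH}, some $t\in\bar E$ induces a fully irreducible $\varphi\in\Out(\Gamma,\sF)$. The group $M=\langle\Gamma,t\rangle$ is the mapping torus of $\varphi$. It is one-ended, and it is normal in $\bar E$ because $Q$ is abelian. Let $\sP$ be its peripheral family from Theorem~\ref{DL}. The image of $\bar E$ in $\Out(\Gamma,\sF)$ commutes with $\varphi$, so $\bar E$ preserves $\sP$. Hence $\bar E$ acts on the tree $J$ of Theorem~\ref{JSJ}.

We claim that $J$ has no QH vertex; the argument is that of Dahmani \cite{Da}. The normal subgroup $\Gamma$ is non-elementary in $M$, so it acts minimally, and hence cocompactly, on $J$. Thus all vertex and edge stabilizers in $M$ have infinite image in $M/\Gamma=\ZZ$. If $v$ is QH, the edges at $v$ have two-ended $M$-stabilizers, and so they have finite $\Gamma$-stabilizers. It follows that $\Gamma_v$ is finitely generated. It is normal in $M_v$ with quotient $\ZZ$. This is impossible, because in a QH group finitely generated normal subgroups of infinite index are finite.

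Let $v$ be a rigid vertex of $J$, put $R=M_v$, and let $C$ be the centralizer of $R$ in $\bar E_v$. Then $C\cap M$ is the finite center of $R$, and $CR$ has finite index in $\bar E_v$ by Theorem~\ref{JSJ}(2). By (R3), $\bar E_v/C$ is relatively hyperbolic, with peripheral subgroups indexed by $\sP_R$. Its coned-off Cayley graph $Y_v$ is admissible for $\bar E_v$, and the edges at $v$ inject into its cone vertices.

Apply the gluing operation to $J$, with the elementary vertices as joints. Each $P\in\sP$ is the $M$-stabilizer of exactly one vertex of the resulting graph. This is a joint if $P$ stabilizes one, and otherwise it is a cone vertex of the unique $Y_v$ with $P\leq M_v$. Every other vertex has finite or two-ended $M$-stabilizer. By Theorem~\ref{DL}, the groups $P\cap\Gamma$ are the members of $\sF$ and possibly some cyclic groups, so this graph is as required.
\end{proof}

\subsection{Lifting of the quotient}

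We begin with a version of the classical rotation number.

\begin{lemma}\label{rotation}
Let $S\leq E$ be amenable, and let $z$ be a central element of $S$ that acts on $G$ as conjugation by an element of $G$ of infinite order. Then there is a homomorphism $\tau\colon S\to\RR$ with $\tau(z)=1$.
\end{lemma}

\begin{proof}
The group $E$ acts on $\partial G$ by homeomorphisms. Let $\Omega$ be the complement of the two fixed points of $z$. It is non-empty and $S$-invariant, and $\langle z\rangle$ acts on it freely, properly and cocompactly. Choose a relatively compact set $\Omega_0$ of orbit representatives, and put $h=j$ on $z^j\Omega_0$. The function $h$ is bounded on compact sets.

For $x\in S$, the function $f_x(\xi)=h(x\xi)-h(\xi)$ is $z$-invariant and bounded on $\Omega_0$, so it is bounded. We have $f_{xy}(\xi)=f_x(y\xi)+f_y(\xi)$ and $f_z=1$. Let $\tau(x)$ be the value on $f_x$ of an $S$-invariant mean on $\Omega$.
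\end{proof}

\begin{lemma}\label{small}
If $Q$ is abelian, then every subgroup $H\leq E$ with finite or two-ended fiber is finitely generated and virtually abelian.
\end{lemma}

\begin{proof}
The group $H$ is virtually polycyclic, so it is enough to find a finite-index subgroup with finite commutator subgroup. This is clear if the fiber is finite. Otherwise a finite-index subgroup $H'$ has a central element $z\in G$ of infinite order. With $\tau$ as in Lemma~\ref{rotation}, the group $[H',H']$ lies in $H'\cap G\cap\ker\tau$, which is finite.
\end{proof}

A \emph{section} is a subgroup of $E$ with finite fiber whose image has finite index in $Q$. A section is virtually polycyclic, so it has a finite-index subgroup that embeds in $Q$. The decompositions above provide sections in every case.

\begin{enumerate}
\item[(S1)] In Lemma~\ref{oneend}, $C_w$ is a section if $E_w/C_wG_w$ is finite. Otherwise $C_w\langle x\rangle$ is a section for any $x\in E_w$ of infinite order modulo $C_wG_w$. If $e$ is an edge at $w$, then $E_eG_w$ has finite index in $E_w$, so we may take $x\in E_e$. Thus $C_w$ lies in a section, which can be chosen to fix any given edge at $w$.
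\item[(S2)] In Lemma~\ref{manyends}(a), every edge stabilizer is a section.
\item[(S3)] In Lemma~\ref{manyends}(b), we may shrink $E$ so that $E_w$ acts by homotheties on the $\RR$-tree $U$ of Theorem~\ref{GH}, extending the action of $\Gamma$. Directions in $U$ have trivial stabilizer in $\Gamma$, because arcs do. So the stabilizer in $E_w$ of a direction at a special point is a section.
\end{enumerate}

For the next lemma, suppose that $Q$ has finite index in the three-dimensional integer Heisenberg group. A \emph{central lift} is an element of $E$ whose image is a non-trivial central element of $Q$. Two central lifts are \emph{equivalent} if they have a common non-trivial power. The central lifts in a given section lie in a two-ended group, so they belong to one equivalence class. We call it the \emph{class} of the section. The part of the proof that concerns $U$ is modeled on the study of stabilizers of arational trees in \cite{GH22}.

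\begin{lemma}\label{heisenberg}
Let $Q$ be as above, and let $G$ be any hyperbolic group, possibly elementary. Then all sections have the same class.
\end{lemma}

\begin{proof}
This is clear if $G$ is finite. Suppose that $G$ is two-ended, and let $S$ and $S'$ be sections. After passing to a finite-index subgroup of $S$, there is $g\in G$ such that $S\times\langle g\rangle$ has finite index in $E$. The commutator subgroup of $S'\cap(S\times\langle g\rangle)$ lies in $S\cap S'$ and contains a central lift, so the classes agree.

Let $G$ be non-elementary, and assume the lemma for its proper factors. Shrinking $E$ does not affect the statement. We first show that some class of central lifts is invariant under conjugation by $G$.

In case (S1), the group $\pi(E_w)/\pi(C_w)$ is virtually cyclic, so $C_w$ contains a central lift. This assigns a class to each block, equivariantly. If two blocks are adjacent to a joint $u$, their classes are those of two sections in $E_u$, and they agree by the two-ended case. So all blocks have the same class.

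In case (S2), the stabilizers of two adjacent edges are sections in a common vertex group. By induction all edges have the same class.

In case (S3), consider a special point $y\in U$. All sections that fix $y$ have the same class. If $\Gamma_y$ is trivial or cyclic, this follows from the elementary case. If $\Gamma_y\in\sF$, these sections fix the corresponding joint, and it follows by induction. So each special point has a class, and it contains every central lift that fixes a direction at this point.

Take a central lift $z$ that fixes a direction at a special point. The ratio of homothety defines a homomorphism on $\pi(E_w)$, which is trivial on the center. So $z$ is an isometry, and it fixes a non-degenerate arc. By Theorem~\ref{GH}(2c), the arc between two distinct special points can be divided into finitely many non-degenerate subarcs, each fixed by a conjugate of $z$. Two consecutive conjugates are equivalent: if their common fixed point is special they fix directions there, and otherwise its stabilizer has finite fiber. Hence all special points of $U$ have the same class, which we assign to the block $w$. Two blocks adjacent to a joint have the same class, by induction applied to that joint.

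In each case we have found a $G$-invariant class. Since $G$ is finitely generated, this class contains an element $z$ that centralizes $G$.

Now let $S$ be any section. We may assume that it embeds in $Q$, so that $[S,S]$ is infinite cyclic and central in $S$. After replacing $z$ by a power, there is $z'\in[S,S]$ with $\pi(z')=\pi(z)$. Then $z'$ acts on $G$ as conjugation by $g=z'z^{-1}\in G$. Every homomorphism $S\to\RR$ vanishes on $z'$, so $g$ has finite order by Lemma~\ref{rotation}. As $g$ commutes with $z$, the elements $z$ and $z'$ are equivalent.
\end{proof}

We return to a non-elementary $G$ and an arbitrary finitely generated nilpotent $Q$.

\begin{proposition}\label{split}
The group $E$ has a finite-index subgroup $G\rtimes S$, where $S$ embeds in $Q$ and $[S,S]$ centralizes $G$.
\end{proposition}

\begin{proof}
By (S1)--(S3) there is a section $S$, and we may assume that it embeds in $Q$. It is enough to show that its image in $\Aut(G)$ is virtually abelian. If not, this finitely generated nilpotent group contains a copy $H$ of the Heisenberg group. Let $z$ generate the center of $H$. For $g\in G$, apply Lemma~\ref{heisenberg} to the sections $H$ and $gHg^{-1}$ of $G\rtimes H$. It shows that $g$ commutes with a non-trivial power of $z$. As $G$ is finitely generated, $z$ has finite order in $\Aut(G)$, which is a contradiction.
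\end{proof}

\section{Proof of the Main Theorem}\label{proof}

We treat abelian quotients first and deduce the general case from them. The lower bound comes last.

\subsection{Abelian quotients}

\begin{theorem}\label{abelian}
Let $\pi\colon E\to\ZZ^k$ be a homomorphism whose kernel $G$ is a non-elementary hyperbolic group. Then $E$ is tame. In particular, it satisfies a quadratic isoperimetric inequality.
\end{theorem}

\begin{proof}
We argue by induction on proper factors of $G$. By Proposition~\ref{hierarchy}, a finite-index subgroup of $E$ has an admissible graph in which the fiber of each vertex stabilizer is elementary or a proper factor of $G$. The stabilizers with elementary fiber are tame by Lemmas~\ref{small} and~\ref{virtual}. The others are tame by induction. Now apply Theorem~\ref{combination} and Lemma~\ref{virtual}.
\end{proof}

\subsection{General case}

The passage to nilpotent quotients uses simultaneous bounds on area and radius, in the spirit of Gersten and Short \cite{GS}.

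\begin{maintheorem}
Let $1\to G\to E\to Q\to 1$ be exact, where $G$ is a non-elementary hyperbolic group and $Q$ is finitely generated and virtually nilpotent of class $c\geq1$. Then $\delta_E(n)\preceq n^{c+1}$.
\end{maintheorem}

\begin{proof}
We may pass to finite-index subgroups. So the case $c=1$ follows from Theorem~\ref{abelian}. Let $c\geq2$. By Proposition~\ref{split}, we may assume that $E=G\rtimes S$, where $S$ is nilpotent of class at most $c$ and $K=[S,S]$ centralizes $G$. Then $K$ is normal in $E$, and $E/K=G\rtimes(S/K)$ satisfies a quadratic isoperimetric inequality by the case $c=1$.

Choose finite generating sets $\mathcal A$ of $G$ and $\mathcal B$ of $S$. The group $E/K$ has a finite presentation on $\mathcal A\cup\mathcal B$ with relators of two types. The first type consists of the relators of $G$ and the relators describing the action of $\mathcal B$ on $\mathcal A$. The second type consists of words in $\mathcal B$ that represent elements of $K$. For a word $u$ in $\mathcal A\cup\mathcal B$, let $\bar u$ be obtained by deleting the letters of $\mathcal A$. This defines a homomorphism of free groups, which kills the relators of the first type.

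For $2\leq j\leq c$, choose a finite generating set $\mathcal K_j$ of the $j$-th term $\gamma_j(S)$ of the lower central series, and put $\mathcal K_{c+1}=\emptyset$. We use a finite presentation of $E$ on all these generators that includes the relators of the first type and the relations
\begin{equation}\label{substitution}
a^{-1}\kappa a=\kappa,\qquad b^{-1}\kappa b=\kappa\, v_{\kappa,b}\qquad(a\in\mathcal A^{\pm1},\ b\in\mathcal B^{\pm1},\ \kappa\in\mathcal K_j),
\end{equation}
where $v_{\kappa,b}$ is a fixed word in $\mathcal K_{j+1}$.

It is enough to fill a word $w$ of length $n$ in $\mathcal A\cup\mathcal B$ that is trivial in $E$. By Theorem~\ref{radius} for $E/K$, it is freely equal to a product of $O(n^2)$ words $u^{-1}ru$, where $r^{\pm1}$ is a relator of $E/K$ and $|u|=O(n)$. We claim that each factor can be changed into $\bar u^{-1}\bar r\bar u$ with $O(n^{c-1})$ relators of $E$.

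This is clear if $r$ is of the first type. If $r$ is of the second type, then $r=\bar r$, and at bounded cost we replace $r$ by a fixed word in $\mathcal K_2$. We conjugate this word by the letters of $u$ one at a time, applying \eqref{substitution} to each of its letters. In each step, the number of letters from $\mathcal K_{j+1}$ grows by at most a constant times the number of letters from $\mathcal K_j$. So there are always $O(n^{j-2})$ letters from $\mathcal K_j$. Each step costs $O(n^{c-2})$ relators, and the whole process costs $O(n^{c-1})$. The letters of $\mathcal A$ do not change the word, so the same process applied to $\bar u^{-1}r\bar u$ ends with the same word. This proves the claim.

We have changed $w$ into a word freely equal to $\bar w$, using $O(n^{c+1})$ relators. The word $\bar w$ has length at most $n$ and is trivial in $S$. By Theorem~\ref{nilpotent}, its area is $O(n^{c+1})$.
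\end{proof}

\subsection{A lower bound}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $\rho=(\rho_1,\dots,\rho_k)\colon Q\to\ZZ^k$ be the map onto the maximal free abelian quotient. Let $F$ be free on $a,b_1,\dots,b_k$, and let $q\in Q$ act by $a\mapsto a$ and $b_i\mapsto b_ia^{\rho_i(q)}$. Put $E=F\rtimes Q$.

Lifts $x_1,\dots,x_k$ of the standard basis of $\ZZ^k$ generate a finite-index subgroup of $Q$. Passing to it does not change the Dehn function, so we assume that they generate $Q$. Then $E$ is obtained from $Q\times\langle a\rangle$ by adding stable letters $b_i$ with the relations
$$b_i^{-1}x_ib_i=x_ia,\qquad b_i^{-1}x_jb_i=x_j\quad(j\neq i).$$

A word $\omega$ in the $x_j$ with $\rho(\omega)=0$ traces a loop in $\ZZ^k$, whose signed areas form a vector $\mu(\omega)\in\Lambda^2\RR^k$. The quotient of $\Lambda^2\RR^k$ by the span of the vectors of the relators of $Q$ is $(\gamma_2(Q)/\gamma_3(Q))\otimes\RR$. It is non-zero because $Q$ is not virtually abelian. After renumbering, $[x_1,x_2]$ has non-zero image in it. Put $\omega_n=[x_1^n,x_2^n]$. Then there is $\varepsilon>0$ such that
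\begin{equation}\label{large}
|\mu(\omega)|\geq\varepsilon n^2\quad\text{whenever }\omega=\omega_n\text{ in }Q.
\end{equation}

The element $\omega_n$ centralizes $F$. So the word $[\omega_n,(b_1\cdots b_k)^n]$ is trivial in $E$, and it has length $O(n)$. A van Kampen diagram for it contains $kn$ disjoint $b_i$-corridors, which join corresponding letters of the two copies of $(b_1\cdots b_k)^n$. One side of the $j$-th corridor is labeled by a word $\omega^{(j)}$ equal to $\omega_n$ in $Q$. If it is a $b_i$-corridor, the other side is labeled by the same word with each $x_i$ replaced by $x_ia$. Put $\mu_j=\mu(\omega^{(j)})$.

Let $D_j$ be the subdiagram between the corridors $j$ and $j+1$. Its boundary is a word in $x_1,\dots,x_k,a$, and traces a loop in $\ZZ^{k+1}$. Up to signs, the area vector of this loop in $\Lambda^2\RR^{k+1}=\Lambda^2\RR^k\oplus\RR^k$ is
$$\nu_j=(\mu_j-\mu_{j+1},\ \iota_i\mu_j),$$
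where $\iota_i$ is contraction with the $i$-th coordinate and $b_i$ is the letter of the $j$-th corridor.

We have $|\nu_j|=O(\mathrm{Area}(D_j))$. Indeed, $\nu_j$ is the sum of the area vectors of the outer boundaries of the outermost annular corridors in $D_j$ and of the cells outside them. Each such cell is a relator of $Q\times\langle a\rangle$ and contributes a bounded amount. For an annular corridor, the area vector of the outer boundary is the image of the area vector of its projection to $\ZZ^k$ under one of finitely many linear maps. Since $\rho$ extends to $E$, the latter is bounded by a constant times the number of enclosed cells.

Any $k$ consecutive corridors carry all the letters $b_1,\dots,b_k$. So the linear map $(\mu_j,\dots,\mu_{j+k})\mapsto(\nu_j,\dots,\nu_{j+k-1})$ is injective: on its kernel the entries are equal to each other and all their contractions vanish. By \eqref{large}, any $k$ consecutive subdiagrams $D_j$ have total area at least $\varepsilon'n^2$, for a constant $\varepsilon'>0$. There are $n-1$ disjoint such groups of subdiagrams, so $\delta_E(n)\succeq n^3$.
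\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} D. Allcock, \emph{An isoperimetric inequality for the Heisenberg groups}, Geom. Funct. Anal. 8 (1998).

\bibitem{BMS} G. Baumslag, C. F. Miller III and H. Short, \emph{Isoperimetric inequalities and the homology of groups}, Invent. Math. 113 (1993).

\bibitem{BFH} M. Bestvina, M. Feighn and M. Handel, \emph{Solvable subgroups of $\Out(F_n)$ are virtually abelian}, Geom. Dedicata 104 (2004).

\bibitem{BLM} J. Birman, A. Lubotzky and J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983).

\bibitem{Bo98} B. H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem{Bo12} B. H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

\bibitem{BG} M. R. Bridson and D. Groves, \emph{The quadratic isoperimetric inequality for mapping tori of free group automorphisms}, Mem. Amer. Math. Soc. 203 (2010).

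\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Da} F. Dahmani, \emph{On suspensions and conjugacy of hyperbolic automorphisms}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{DK} F. Dahmani and S. Krishna M S, \emph{Relative hyperbolicity of hyperbolic-by-cyclic groups}, Groups Geom. Dyn. 17 (2023).

\bibitem{DKM} F. Dahmani, S. Krishna M S and J. P. Mutanguha, \emph{Hyperbolic hyperbolic-by-cyclic groups are cubulable}, arXiv:2306.15054.

\bibitem{DL} F. Dahmani and R. Li, \emph{Relative hyperbolicity for automorphisms of free products and free groups}, J. Topol. Anal. 14 (2022).

\bibitem{Ep} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{GHR} S. M. Gersten, D. F. Holt and T. R. Riley, \emph{Isoperimetric inequalities for nilpotent groups}, Geom. Funct. Anal. 13 (2003).

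\bibitem{GS} S. M. Gersten and H. Short, \emph{Some isoperimetric inequalities for kernels of free extensions}, Geom. Dedicata 92 (2002).

\bibitem{Gr} M. Gromov, \emph{Hyperbolic groups}, in Essays in group theory, Springer, 1987.

\bibitem{GH19} V. Guirardel and C. Horbez, \emph{Algebraic laminations for free products and arational trees}, Algebr. Geom. Topol. 19 (2019).

\bibitem{GH22} V. Guirardel and C. Horbez, \emph{Boundaries of relative factor graphs and subgroup classification for automorphisms of free products}, Geom. Topol. 26 (2022).

\bibitem{GL15} V. Guirardel and G. Levitt, \emph{Splittings and automorphisms of relatively hyperbolic groups}, Groups Geom. Dyn. 9 (2015).

\bibitem{GL17} V. Guirardel and G. Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).

\bibitem{Ho14} C. Horbez, \emph{The Tits alternative for the automorphism group of a free product}, arXiv:1408.0546.

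\bibitem{Ho17} C. Horbez, \emph{The boundary of the outer space of a free product}, Israel J. Math. 221 (2017).

\bibitem{Hr} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).

\bibitem{Iv} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.

\bibitem{Li} P. A. Linnell, \emph{On accessibility of groups}, J. Pure Appl. Algebra 30 (1983).

\bibitem{LW} C. Llosa Isenrich and J. Weis, \emph{A Brown theorem for Dehn functions of graphs of groups}, arXiv:2608.07191.

\bibitem{Ma} N. Macura, \emph{Quadratic isoperimetric inequality for mapping tori of polynomially growing automorphisms of free groups}, Geom. Funct. Anal. 10 (2000).

\bibitem{Pa} P. Papasoglu, \emph{On the asymptotic cone of groups satisfying a quadratic isoperimetric inequality}, J. Differential Geom. 44 (1996).

\bibitem{Sun} Q. Sun, \emph{Quadratic isoperimetric inequality for mapping tori of hyperbolic groups}, arXiv:2312.08954.

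\bibitem{Th} W. P. Thurston, \emph{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982).

\end{thebibliography}

\end{document}
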